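\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathsf J}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{The relaxed Neumann problem. All homogenized limits of arbitrary domains in dimension three and higher.}
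\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Key words and phrases:} Homogenization, Neumann problem, varying domains, Dirichlet forms, multi-continuum models, brush-type domain.

\noindent{\bf Mathematical Subject Classification 2020:} 35B27, 35J25, 31C25, 49J45

\begin{abstract}
We determine the possible limits of $-\Delta u+u=f$, with Neumann boundary conditions, along arbitrary sequences of open subsets of a bounded convex set $D\subset\R^d$, $d\ge3$. Nothing is assumed about periodicity, regularity, connectedness or the limit density of the sets. A subsequence always converges to a problem posed on an ``unfolded domain'', a measure space over $D$ endowed with a Dirichlet form. Such a problem is a limit if and only if it has a diffusion matrix and, for every finite partition distinguished by its solutions, the densities and conductivities of the parts are at almost every point those of disjoint periodic phases, up to closure and loss of conductivity. In particular, every problem with diffusion matrix at most $(1-1/d)I$ is a limit, and this constant is sharp.
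\end{abstract}

\section{Introduction}

One of the basic questions of homogenization is what happens to a boundary value problem when its domain degenerates. For Dirichlet conditions there is a complete answer. After the discovery of the ``strange term'' \cite{CM,MK}, Dal Maso and Mosco \cite{DM} showed that the limits of the Laplacian along arbitrary sequences of open sets are exactly the operators $-\Delta+\mu$, where $\mu$ is a nonnegative measure vanishing on sets of zero capacity.

For Neumann conditions many different limits are known. Perforated domains with uniform extension operators give an elliptic equation with new coefficients \cite{BDD}. Weakly connected domains give coupled systems, and domains with traps give memory terms \cite{MK,Br}. Cracks and sieves give transmission conditions \cite{Co}, which are classified in \cite{DFZ} when the holes concentrate on a smooth hypersurface. Thin domains give equations in lower dimension \cite{HR} or on graphs \cite{PR}. Each of these results relies on a geometric hypothesis which determines the form of the limit in advance.

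We take as our point of departure the paper of Arrieta and Dom\'inguez-de-Tena \cite{AD} on brush domains, which continues \cite{BC,GGM}. Their teeth are rescaled copies of a model tooth of general shape, placed without periodicity, with a limit density that may vanish. The limit problem is posed on a larger, unfolded domain, and the diffusion there is degenerate. This suggests two questions. Does \emph{every} sequence of Neumann problems have a limit on some unfolded domain? If so, which limit problems occur?

We answer the first question in all dimensions and the second for $d\geq3$, see Theorem \ref{thm:main}. The limit may consist of infinitely many interacting continua over each point, with degenerate diffusion and singular exchanges. The only obstruction to realizing such an object is that the continua compete for space, and this competition is described pointwise by periodic cell problems. The exchanges between continua lying over the same point are subject to no constraint. To our knowledge, no characterization of the weak limits of Neumann problems on arbitrary domains was available.

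The closest earlier results vary the coefficients in a fixed domain. Mosco \cite{Mo} proved that limits of diffusion energies are Dirichlet forms. Camar-Eddine and Seppecher \cite{CS} proved that in dimension three all Dirichlet forms vanishing on constants are obtained. Their conductivities are unbounded, so that conduction costs no volume, and the underlying measure space is fixed. Here the conductivity equals one and the measure space is an unknown. For uniformly elliptic mixtures, the pointwise description of limits by periodic ones is the locality theorem of Tartar and of Dal Maso and Kohn, see \cite{Ra} and \cite[Chapter 2]{Al}. Our theorem gives a description of this kind when ellipticity and $L^2$ compactness are both lost.

Section \ref{sec:statement} contains the definitions and the main result. Section \ref{sec:tools} collects the tools, and Section \ref{sec:proof} gives the proof. In Section \ref{sec:interp} we make the condition of the theorem explicit in several cases and return to brushes. Two auxiliary proofs are placed in the Appendix.

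\section{Statement of the problem}\label{sec:statement}

\subsection{Description of the problem}

Let $D\subset\R^d$ be bounded, open and convex. Given open sets $\Omega_n\subset D$ and $f\in L^2(D)$, we study the solutions $u_n\in H^1(\Omega_n)$ of
\begin{equation}\label{eq:neumann}
\int_{\Omega_n}\nabla u_n\cdot\nabla v+\int_{\Omega_n}u_nv=\int_{\Omega_n}fv\qquad\forall v\in H^1(\Omega_n).
\end{equation}

\begin{definition}
An \emph{unfolded domain} is a quadruple $\X=(X,m,\E,\pi)$ where
\begin{enumerate}
\item $(X,m)$ is a finite measure space;
\item $\E$ is a symmetric Dirichlet form on $L^2(X,m)$, with dense domain $H$, such that $1\in H$ and $\E(1,1)=0$;
\item $\pi:X\to D$ has components in $H$, and the image measure $\pi_\#m$ is at most Lebesgue measure.
\end{enumerate}
We denote by $L\ge0$ the operator of $\E$ and put $R_\lambda=\lambda(\lambda+L)^{-1}$. For $g\in L^1(X)$, $\pi_*g$ is the density of $\pi_\#(gm)$.
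\end{definition}

An open set $\Omega\subset D$ is an unfolded domain, with $m=dx$, $\pi(x)=x$ and the Dirichlet integral on $H^1(\Omega)$. So is the limit problem of \cite{AD}. In the notation of that paper, $X$ is the union of the base and of $\Omega'\times Y$, the latter with weight $\theta$ and with $\pi(x,\xi,y)=(x,y)$, and the measurable sets are generated by the energy space.

We compare different unfolded domains through the joint distribution of position and solutions. The data of a problem are allowed to depend on earlier solutions.

\begin{definition}
A \emph{cascade} is a finite list of integers $\lambda_j\geq1$ and functions $F_j\in C_c^\infty(\R^{d+j-1})$, $1\le j\le k$. Its solution on $\X$ is $u=(u^1,\dots,u^k)$, where
\[
u^j=R_{\lambda_j}F_j(\pi,u^1,\dots,u^{j-1}).
\]
Its \emph{law} is the measure $\Phi_\#m$ on $\R^{d+k}$, where $\Phi=(\pi,u)$. We say that $\X_n\to\X$ if the laws of every cascade converge weakly.

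An \emph{observable} is an expression $F(\Phi)$, with $F$ smooth and $\Phi$ coming from a cascade. We call $\X$ \emph{reduced} if the observables are dense in $L^2(X)$.
\end{definition}

This is convergence of Young measures, in the spirit of \cite{Zh,KS,BS}. Being reduced is a normalization. If we restrict $m$ and $\E$ to the $\sigma$-algebra generated by the observables, whose $L^2$ space is invariant under $R_\lambda$, we get a reduced unfolded domain with the same laws.

\subsection{Main result}

\begin{definition}
A measurable field $a$ of symmetric matrices on $X$, with $0\le a\le I$, is the \emph{diffusion matrix} of $\X$ if
\begin{equation}\label{eq:diff}
\E\big(\phi(\pi),v\,\phi(\pi)\big)-\tfrac12\E\big(\phi(\pi)^2,v\big)=\int_Xv\;a\nabla\phi(\pi)\cdot\nabla\phi(\pi)\,dm
\end{equation}
for all $\phi\in C^\infty(\R^d)$ and all bounded $v\in H$.
\end{definition}

An open set has $a=I$. The limit in \cite{AD} has $a=I$ on the base and $a=e_d\otimes e_d$ on the teeth. Notice that \eqref{eq:diff} only prescribes the energy density of functions of the position $\pi$.

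Let $\T=\R^d/\Z^d$. For $P\subset\T$ measurable and $\kappa\ge0$, define a symmetric matrix by
\[
A^\kappa(P)\xi\cdot\xi=\inf_{w\in C^\infty(\T)}\int_\T(\kappa+\one_P)|\xi+\nabla w|^2 .
\]
If $P$ is Lipschitz, $A(P):=A^0(P)$ is the usual homogenized matrix of the periodic Neumann problem in $P$.

\begin{definition}
A \emph{tuple} is a list $(\theta,A)=(\theta_i,A_i)_{i=1}^N$ of numbers $\theta_i\ge0$, with $\sum\theta_i\le1$, and symmetric matrices $A_i\ge0$. It belongs to $\G_N^\kappa$ if there are measurable sets $P_1^n,\dots,P_N^n\subset\T$, pairwise disjoint for each $n$, such that
\[
\lim_n|P_i^n|=\theta_i,\qquad \lim_nA^\kappa(P^n_i)\ge A_i\qquad(1\le i\le N).
\]
We write $\G_N=\G_N^0$. An unfolded domain is \emph{admissible} if it has a diffusion matrix $a$ and, for every finite measurable partition $X_1,\dots,X_N$ of $X$,
\begin{equation}\label{eq:pack}
\big(\pi_*\one_{X_i}(x),\ \pi_*(a\one_{X_i})(x)\big)_{i=1}^N\in\G_N\qquad\text{for a.e. }x\in D.
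\end{equation}
\end{definition}

The sets $\G^\kappa_N$ are compact, and they are stable under decreasing the matrices.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Let $d\ge1$. Every sequence of open subsets of $D$ has a subsequence which converges to a reduced unfolded domain with a diffusion matrix.
\item Let $d\ge3$. A reduced unfolded domain is a limit of open subsets of $D$ if and only if it is admissible. The open sets can be taken smooth and connected, and the ``if'' part does not require reducedness.
\end{enumerate}
\end{theorem}

The following consequence does not involve our notion of convergence.

\begin{corollary}\label{cor:weak}
Let $d\ge3$ and let $K$ be an operator on $L^2(D)$. There are open sets $\Omega_n\subset D$ such that, for every $f$, the solutions of \eqref{eq:neumann} extended by zero converge weakly to $Kf$, if and only if
\[
Kf=\pi_*\big((1+L)^{-1}(f\circ\pi)\big)
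\]
for some admissible unfolded domain.
\end{corollary}

\begin{proof}
If $\Omega_n\to\X$ and $f,\phi\in C_c^\infty$, then $\int_{\Omega_n}\phi u_n\to\int_X\phi(\pi)R_1f(\pi)\,dm$. All the operators are contractions, so this extends to $f,\phi\in L^2(D)$. Now apply Theorem \ref{thm:main}.
\end{proof}

Up to a constant factor, admissibility is automatic.

\begin{corollary}\label{cor:univ}
Let $d\ge3$. Every unfolded domain with diffusion matrix $a\le(1-\frac1d)I$ is a limit of smooth connected open subsets of $D$. This is false for every larger constant.
\end{corollary}

\begin{remark}
The sets $\G_N$ are finite-dimensional and depend only on $d$ and $N$. We have a closed formula for $\G_1$, but only partial descriptions for $N\ge2$, see Section \ref{sec:interp}. We do not characterize the limits for $d=2$, where disjoint phases cannot cross.
\end{remark}

\subsection{Overview of the method}

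The limit space is built from the laws of the observables. To prove that it is admissible, we cut $\Omega_n$ along level sets of solutions and test periodic cell problems with fluxes carried by the pieces.

The converse has two parts. First we realize all finite systems of coupled diffusions whose coefficients are positive and lie in $\G_N$. Then we approximate an admissible $\X$ by such systems. This is the main difficulty. Mollifying $\X$ would split each continuum into many, which destroys \eqref{eq:pack}. We therefore take the continua to be the parts of a true partition of $X$. The partition is chosen so that, up to a small error, the solution of a given cascade is affine on each part, and the flux between two parts is a nonnegative multiple of the jump of the solution.

\subsection{Notation}

We write $\E(v)=\E(v,v)$, $\|v\|_H^2=\E(v)+\|v\|_{L^2}^2$ and $\square=(0,1)^d$. Matrices carry the Euclidean norm, and $|\xi|_A^2=A\xi\cdot\xi$. For a periodic matrix field $b$, $b^{\rm hom}$ is its homogenized matrix. Constants $C$ may vary from one formula to the next. If $t$ is an observable, $t_n$ is its value on $\Omega_n$ and $t$ its value on $\X$.

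We use the following facts on Dirichlet forms \cite{BH,FOT}. The operator $R_\lambda$ preserves positivity and $R_\lambda1=1$. We have $\E(v)=\lim_{\lambda\to\infty}\lambda\langle v-R_\lambda v,v\rangle$, and $H$ is the set where the limit is finite. The space $H\cap L^\infty$ is stable under smooth functions of several variables, and $\E(vw)^{1/2}\le\|v\|_\infty\E(w)^{1/2}+\|w\|_\infty\E(v)^{1/2}$.

We also use $H$-convergence of uniformly elliptic bounded symmetric matrices \cite[Chapter 1]{Al}. It is local, it follows from a.e.\ convergence, and it implies convergence of the Neumann and periodic problems. Fine layers of $A$ and $A'$, with unit normal $e$ and proportions $1-\tau$ and $\tau$, $H$-converge to the matrix $A^*$ given by
\begin{equation}\label{eq:lam}
|\xi|^2_{A^*}=\min_{s\in\R}\Big\{(1-\tau)\Big|\xi-\frac{s\,e}{1-\tau}\Big|_A^2+\tau\Big|\xi+\frac{s\,e}{\tau}\Big|^2_{A'}\Big\}.
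\end{equation}

\section{Tools and functional framework}\label{sec:tools}

\subsection{Cascades}

On every unfolded domain $|u^j|\le\|F_j\|_\infty$. Using cut-off functions, we can therefore merge finitely many cascades into one, and the observables are stable under smooth composition and under $R_\lambda$, $\lambda\in\mathbb N$. Each observable is bounded in $L^\infty(\Omega)\cap H^1(\Omega)$, uniformly over the open sets $\Omega\subset D$.

\begin{lemma}\label{lem:metric}
There is a countable family of cascades such that the solution of any cascade is approximated in $L^\infty$ by solutions from this family, uniformly over all unfolded domains. In particular, the convergence of unfolded domains is induced by a pseudometric.
\end{lemma}

\begin{proof}
Take the $\tilde F_j$ in countable uniformly dense subsets of $C_c^\infty$, and use
$\|u^j-\tilde u^j\|_\infty\le\|F_j-\tilde F_j\|_\infty+\operatorname{Lip}(F_j)\sum_{l<j}\|u^l-\tilde u^l\|_\infty$.
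\end{proof}

Thus a limit of limits of open sets is a limit of open sets. A cascade can be written as
\begin{equation}\label{eq:g}
Lu=g(\pi,u),\qquad g^j(x,z)=\lambda_j\big(F_j(x,z_1,\dots,z_{j-1})-z_j\big).
\end{equation}

\begin{lemma}\label{lem:stab}
If $\ell\in H^k$ satisfies $|\E(\ell,v)-\int g(\pi,\ell)v\,dm|\le\delta\|v\|_H$ for all $v\in H$, then $\|\ell-u\|_{L^2}\le C\delta$, where $C$ depends only on the cascade.
\end{lemma}

\begin{proof}
Testing the $j$-th equation with $\ell^j-u^j$ gives
$\|\ell^j-u^j\|_H\le\delta+\lambda_j\operatorname{Lip}(F_j)\sum_{l<j}\|\ell^l-u^l\|_{L^2}$.
\end{proof}

\subsection{Multi-continuum systems}

A tuple is \emph{positive} if all $\theta_i>0$ and all $A_i>0$. Let $(\theta,A)(x)$ be a bounded, uniformly positive, measurable field of tuples on $D$, and let $0\le c_{ij}\in L^\infty(D)$. The associated \emph{system} is the unfolded domain $X=D\times\{1,\dots,N\}$, with measure $\theta_i\,dx$ on the $i$-th copy of $D$, $\pi(x,i)=x$, $H=H^1(D)^N$ and
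\[
\E(v)=\sum_i\int_DA_i\nabla v_i\cdot\nabla v_i+\sum_{i<j}\int_Dc_{ij}(v_i-v_j)^2 .
\]

\begin{lemma}\label{lem:cont}
Consider systems with the same $N$ and uniform upper and lower bounds. If $\theta^n\to\theta$ and $c^n\to c$ weakly$^*$, and each $A_i^n$ $H$-converges to $A_i$, then the systems converge.
\end{lemma}

\begin{proof}
The solutions of a cascade are bounded in $H^1(D)^N$, hence compact in $L^2$. So the terms of order zero pass to the limit, and the fluxes do so by $H$-convergence. By induction along the cascade, the solutions converge in $L^2$ to those of the limit system.
\end{proof}

\subsection{Elementary cells}

In this subsection $d\ge3$ and $N$ is fixed. Let $s_i=i/(N+1)$ and $0<r<1/(8N+8)$. Define the following subsets of $\T$:
\begin{align*}
W_i(r)&=\{y:\ |y_l-s_i|<r\text{ for at least two indices }l\in\{1,2,3\}\},\\
Z_{ij}(r)&=\{y:\ |y_1-s_j|\le r/2,\ |y_2-s_i|\le r/2,\ s_i+r\le y_3\le s_j-r\}\qquad(i<j),\\
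V_i(r)&=\T\setminus\Big(\bigcup_{j\ne i}\overline{W_j(2r)}\cup\bigcup_{j<l}Z_{jl}(r)\Big).
\end{align*}
The $W_i$ are pairwise disjoint lattices of bars. The box $Z_{ij}$ reserves room for a channel from $W_i$ to $W_j$, and $W_i(r)\subset V_i(r)$.

An \emph{elementary cell} is a list $(Y_1,\dots,Y_N)$ of one of two types:
\begin{itemize}
\item[(I)] $Y_i=W_i(r_i)$ for all $i$, with any radii $r_i$ in the above range;
\item[(II)] $Y_p=V_p(r)$ for one index $p$, and $Y_i=W_i(r)$ for $i\ne p$. Here we set $r_i=r$ for all $i$.
\end{itemize}
Its tuple is $(|Y_i|,A(Y_i))_i$.

The $Y_i$ are disjoint Lipschitz polyhedra, and $Y_i\cap\square$ is connected. For $V_i$ this is seen as follows. Call a coordinate \emph{free} if it lies outside $\bigcup_j[s_j-2r,s_j+2r]$. From any point of $V_i$ we can move $y_1$ and $y_2$ away from the nearest $s_j$ until both are free. When two of $y_1,y_2,y_3$ are free, all remaining coordinates can be moved at will.

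On a circle of $\T$ parallel to $e_l$ we have $\int(\xi_l+\partial_lw)^2\ge\xi_l^2$. Counting the circles contained in each set and summing over $l$, we get
\begin{equation}\label{eq:cells}
4r^2I\le A(W_i(r))\le|W_i(r)|\,I\le12r^2I,\qquad A(V_i(r))\ge(1-4Nr)^2I .
\end{equation}

Given disjoint measurable sets $P_1,\dots,P_N\subset\T$, we define their \emph{mixture} $(\vartheta_i(y),b_i(y))_i$. On $P_p$ it is the tuple of the cell of type (II) with index $p$. Elsewhere it is the tuple of the cell of type (I) with all radii $r$. Put $\gamma_r=(1-4Nr)^2/(1+4r^2)$ and $\tau_{r,i}(s)=(1-s)|W_i(r)|+s|V_i(r)|$. By \eqref{eq:cells}, $b_i\ge\gamma_r(4r^2+\one_{P_i})I$, so that
\begin{equation}\label{eq:mix}
\int_\T\vartheta_i=\tau_{r,i}(|P_i|),\qquad b_i^{\rm hom}\ge\gamma_rA^{4r^2}(P_i).
\end{equation}
As $r\to0$, $\gamma_r\to1$ and $\tau_{r,i}(s)\to s$.

The next result is a variant of the homogenization of weakly connected domains of Khruslov and Briane \cite{MK,Br}. It is proved in the Appendix.

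\begin{prop}\label{prop:cells}
\begin{enumerate}
\item Suppose that, on each cube of a grid, the coefficients of a system are constant and $(\theta,A)$ is the tuple of an elementary cell. Then the system is a limit of open subsets of $D$.
\item If the $P_i\subset\T$ are disjoint unions of cubes of a grid, their mixture satisfies $(\int\vartheta_i,b_i^{\rm hom})_i\in\G_N$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem:soft}
For $d\ge3$, $\G_N=\bigcap_{\kappa>0}\G_N^\kappa$.
\end{lemma}

\begin{proof}
One inclusion follows from $A(P)\le A^\kappa(P)$. For the other, let $\kappa=4r^2$. By Proposition \ref{prop:cells}(ii) and \eqref{eq:mix}, $(\tau_{r,i}(|P_i|),\gamma_rA^\kappa(P_i))_i\in\G_N$ when the $P_i$ are unions of cubes. This extends to disjoint measurable sets, because $A^\kappa$ is continuous under convergence in measure. Hence $(\tau_{r,i}(\theta_i),\gamma_rA_i)_i\in\G_N$ for all $(\theta,A)\in\G_N^\kappa$. Now let $r\to0$.
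\end{proof}

\section{Derivation of the results}\label{sec:proof}

We prove compactness in Subsection \ref{ss:comp} and the necessity of admissibility in Subsection \ref{ss:nec}. The remaining subsections prove its sufficiency.

\subsection{Convergences}\label{ss:comp}

\begin{prop}\label{prop:comp}
Every sequence of open sets $\Omega_n\subset D$ has a subsequence converging to a reduced unfolded domain.
\end{prop}

\begin{proof}
By Lemma \ref{lem:metric} we may assume that the laws of all cascades converge. Let $X$ be a product of compact intervals, one for each observable, each containing the range of that observable. Kolmogorov's extension theorem gives a measure $m$ on $X$ whose finite-dimensional marginals are the limits of the joint laws of the $t_n$. Denote by $t$ the coordinate function with index $t$.

A relation $t=F(t^1,\dots,t^p)$ between observables holds $m$-a.e., because the integral of the square of the difference passes to the limit. So the coordinates form an algebra, stable under smooth composition and dense in $L^2(X)$.

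For $\lambda\in\mathbb N$, define $R_\lambda t$ to be the coordinate with index $R_\lambda t$. The relations
\[
\|R_\lambda t\|\le\|t\|,\quad\langle R_\lambda t,s\rangle=\langle t,R_\lambda s\rangle,\quad\langle R_\lambda t,t\rangle\ge0,\quad\langle R_\lambda (t^2),s^2\rangle\ge0,\quad R_\lambda1=1
\]
pass to the limit, and so do linearity and the resolvent identity for $R_\lambda/\lambda$. Hence the $R_\lambda$ extend to symmetric, positivity preserving contractions of $L^2(X)$. Moreover
\begin{equation}\label{eq:fin}
\lambda\langle t-R_\lambda t,t\rangle\le\sup_n\int_{\Omega_n}|\nabla t_n|^2<\infty ,
\end{equation}
so $R_\lambda\to I$ strongly. Therefore $R_\lambda=\lambda(\lambda+L)^{-1}$, where $L$ is the operator of a Dirichlet form $\E$ with $\E(1)=0$.

Let $\pi$ be given by the observables $x_1,\dots,x_d$. Its components are in $H$ by \eqref{eq:fin}, and $\pi_\#m=\lim\one_{\Omega_n}dx\le\one_D\,dx$. By construction $\X$ is reduced and $\Omega_n\to\X$.
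\end{proof}

\subsection{Limit problem}\label{ss:nec}

Throughout this subsection $\Omega_n\to\X$ and $\X$ is reduced. Let $\mathcal D$ be the linear space of observables of the form $R_1s$. It is dense in $H$, and it contains every $R_\lambda s=R_1(\lambda s+(1-\lambda)R_\lambda s)$. For $w=R_1s$ and any observable $t$,
\begin{equation}\label{eq:en}
\int_{\Omega_n}\nabla w_n\cdot\nabla t_n=\int_{\Omega_n}(s_n-w_n)t_n\longrightarrow\E(w,t).
\end{equation}
By Lemma \ref{lem:metric}, along a subsequence $\int t_n\nabla w_n$ converges for all observables $t$ and all $w\in\mathcal D$. By \eqref{eq:en} the limit is bounded by $\|t\|_{L^2}\E(w)^{1/2}$. Hence there is a bounded linear map $\J:H\to L^2(X;\R^d)$ such that
\begin{equation}\label{eq:J}
\int_{\Omega_n}t_n\nabla w_n\longrightarrow\int_Xt\,\J w\,dm\qquad(w\in\mathcal D).
\end{equation}

\begin{prop}\label{prop:diff}
$\X$ has a diffusion matrix $a$, and $\J(\phi(\pi))=a\nabla\phi(\pi)$ for smooth $\phi$. Moreover, for $w=R_\lambda\phi(\pi)$ and every observable $t$,
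\begin{equation}\label{eq:loc}
\lim_{\lambda\to\infty}\limsup_{n\to\infty}\Big|\int_{\Omega_n}t_n|\nabla w_n|^2-\int_Xt\,|\nabla\phi(\pi)|_a^2\,dm\Big|=0 .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1 (Truncation):} We use a truncation in the manner of \cite{BM}. Let $\psi$ be another smooth function, $w'=R_\lambda\psi(\pi)$, $h=w-\phi(\pi)$ and $h'=w'-\psi(\pi)$. Since $w_n$ minimizes $\int|\nabla v|^2+\lambda\int|v-\phi|^2$, we have $\|\nabla w_n\|^2+\lambda\|h_n\|^2\le C$, and similarly for $w'_n$.

Let $T_n$ be the truncation of $h_n$ at the levels $\pm\eps$. Testing the equation of $w_n$ with $h_n-T_n$ gives $\int_{\{|h_n|>\eps\}}(\nabla h_n+\nabla\phi)\cdot\nabla h_n\le0$. Therefore
\[
\|\nabla(h_n-T_n)\|\le C\,|\{|h_n|>\eps\}|^{1/2}\le\frac{C}{\eps\sqrt\lambda}.
\]
Testing the equation of $w_n'$ with $t_nT_n$ gives
\[
\Big|\int t_n\nabla w_n'\cdot\nabla T_n\Big|\le C\lambda\|h_n'\|\,\|h_n\|+C\eps .
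\]
As $n\to\infty$, $\lambda\|h_n\|^2\to\lambda\|h\|_{L^2(X)}^2$. This tends to $0$ as $\lambda\to\infty$ by the spectral theorem, because $\phi(\pi)\in H$. Letting $n\to\infty$, $\lambda\to\infty$ and $\eps\to0$ in this order, we get $\int t_n\nabla w_n'\cdot\nabla h_n\to0$. Since $w'\to\psi(\pi)$ in $H$, \eqref{eq:J} yields
\begin{equation}\label{eq:loc2}
\lim_{\lambda\to\infty}\limsup_{n\to\infty}\Big|\int t_n\nabla w_n\cdot\nabla w_n'-\int_Xt\,\nabla\phi(\pi)\cdot\J(\psi(\pi))\,dm\Big|=0 .
\end{equation}

\textbf{Step 2 (The matrix):} The first integral in \eqref{eq:loc2} is symmetric in $\phi$ and $\psi$. Hence $\nabla\phi(\pi)\cdot\J(\psi(\pi))=\nabla\psi(\pi)\cdot\J(\phi(\pi))$. Define $ae_j=\J\pi_j$. Then $a$ is symmetric, $\J(\phi(\pi))=a\nabla\phi(\pi)$, and \eqref{eq:loc} holds.

For $\phi(x)=\xi\cdot x$, the number $q=\int t^2a\xi\cdot\xi\,dm$ is the iterated limit both of $\int t_n^2|\nabla w_n|^2$ and of $\int t_n^2\,\xi\cdot\nabla w_n$. So $0\le q\le|\xi|\,\|t\|_{L^2}\sqrt q$ for all observables $t$, which gives $0\le a\le I$.

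\textbf{Step 3 (The identity):} For $v\in\mathcal D$, \eqref{eq:en} gives
\[
\int v_n|\nabla w_n|^2=\int\nabla w_n\cdot\nabla(v_nw_n)-\frac12\int\nabla(w_n^2)\cdot\nabla v_n\longrightarrow\E(w,vw)-\tfrac12\E(w^2,v).
\]
As $\lambda\to\infty$, $w\to\phi(\pi)$ strongly in $H$ and stays bounded in $L^\infty$. So $vw$ and $w^2$ converge weakly in $H$, and \eqref{eq:loc} gives \eqref{eq:diff} for $v\in\mathcal D$. Every bounded $v\in H$ is the limit in $H$ of a uniformly bounded sequence of functions $R_\lambda s\in\mathcal D$, so \eqref{eq:diff} holds in general.
\end{proof}

\begin{prop}\label{prop:nec}
If $d\ge3$, then $\X$ is admissible.
\end{prop}

\begin{proof}
\textbf{Step 1 (Cutting the domains):} Given a partition of $X$, approximate its indicator functions in $L^2$ by observables $F_i(\Phi)$ of one cascade, with law $\mu$. After adding small constants, $\mu\{F_i=F_j\}=0$ for $i\ne j$. The sets $U_i=\{F_i>F_j\ \forall j\ne i\}$ are open and disjoint, $\mu(\partial U_i)=0$, and the sets $\Phi^{-1}(U_i)$ approximate the partition in measure. The corresponding tuples converge in $L^1(D)$ and $\G_N$ is closed. So we may assume $X_i=\Phi^{-1}(U_i)$.

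Let $(\theta,A)(x)$ be the tuple in \eqref{eq:pack}. The sets $P_i^n=\{x\in\Omega_n:\Phi_n(x)\in U_i\}$ are disjoint, and $\one_{P_i^n}\to\theta_i$ weakly$^*$.

\textbf{Step 2 (Cell problems):} Fix $\kappa>0$ and an open cube $Q\subset D$, regarded as a period cell. Along a subsequence, the matrices $A^\kappa$ of the rescaled sets $P_i^n\cap Q$ converge to matrices $\hat A_i$. Then $(\fint_Q\theta_i,\hat A_i)_i\in\G_N^\kappa$.

Fix $i$ and $\xi$. Let $v_n$ be the $Q$-periodic minimizer, with zero mean, of $\int_Q(\kappa+\one_{P^n_i})|\xi+\nabla v|^2$. By the De Giorgi--Nash theorem, a subsequence converges to some $v$ uniformly and weakly in $H^1(Q)$. We have $\int_Q\nabla v=0$ and $\fint_Q|\nabla v|^2\le C_\kappa|\xi|^2$.

Let $w=R_\lambda(\xi\cdot\pi)$ and $t=\chi(\Phi)$, where $\chi\in C_c^\infty(U_i\cap(Q\times\R^k))$ and $0\le\chi\le1$. Since $t_n$ vanishes outside $P_i^n\cap Q$,
\begin{equation}\label{eq:dual}
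\int_{P_i^n\cap Q}|\xi+\nabla v_n|^2\ge2\int_{\Omega_n}t_n\nabla w_n\cdot(\xi+\nabla v_n)-\int_{\Omega_n}t_n^2|\nabla w_n|^2 .
\end{equation}
Testing the equation of $w_n$ with $t_n(v_n-v)\in H^1(\Omega_n)$ gives
\[
\Big|\int_{\Omega_n}t_n\nabla w_n\cdot\nabla(v_n-v)\Big|\le C_{\lambda,t}\|v_n-v\|_\infty\longrightarrow0 .
\]
By \eqref{eq:J}, $\one_{\Omega_n}t_n\nabla w_n$ converges weakly in $L^2(D)$ to $\pi_*(t\,\J w)$. We let $n\to\infty$ and then $\lambda\to\infty$ in \eqref{eq:dual}. Proposition \ref{prop:diff} gives
\[
|Q|\,\hat A_i\xi\cdot\xi\ge2\int_Xt\,a\xi\cdot(\xi+\nabla v(\pi))\,dm-\int_Xt^2a\xi\cdot\xi\,dm .
\]
Now let $\chi$ increase to the indicator function of $U_i\cap(Q\times\R^k)$. We obtain
\[
\hat A_i\xi\cdot\xi\ge\fint_QA_i\xi\cdot\xi+2\fint_QA_i\xi\cdot\nabla v\ge\fint_QA_i\xi\cdot\xi-C_\kappa|\xi|^2\Big(\fint_Q\Big|A_i-\fint_QA_i\Big|^2\Big)^{1/2}.
\]
Shrinking $Q$ to a Lebesgue point $x$ of $(\theta,A)$ shows that $(\theta,A)(x)\in\G_N^\kappa$. As $\kappa$ is arbitrary, Lemma \ref{lem:soft} concludes the proof.
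\end{proof}

\subsection{Realization of systems}

From now on $d\ge3$. For small $r$, define
\[
\mathcal T_r(\theta,A)=\big(\tau_{r,i}(\theta_i),\ \gamma_r(A_i+4r^2I)\big)_{i=1}^N .
\]

\begin{prop}\label{prop:real}
Every system whose tuple lies a.e.\ in $\mathcal T_r(\G_N)$ is a limit of open subsets of $D$, whatever the exchange coefficients $c_{ij}$.
\end{prop}

\begin{proof}
Call a set of positive tuples \emph{realizable} if every system whose tuple takes finitely many values, all in this set, is a limit of open subsets of $D$. By Lemma \ref{lem:cont} it suffices to check systems which are constant on the cubes of a grid. By Proposition \ref{prop:cells}(i), the tuples of the elementary cells form a realizable set. Let $\M$ be a maximal realizable set containing it, given by Zorn's lemma.

\textbf{Step 1 (Limits):} Let $(\theta^n,A^n)$ be finitely valued fields with values in $\M$, uniformly positive and bounded. Suppose that they converge, as in Lemma \ref{lem:cont}, to a constant tuple. Then this tuple is in $\M$. Indeed, we can substitute $(\theta^n,A^n)$ for it on every cube where it is used. By locality of $H$-convergence and Lemma \ref{lem:cont}, adding it to $\M$ preserves realizability.

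In particular, $\M$ is closed under periodic homogenization of finitely valued fields, under lamination, and under limits which are positive tuples.

\textbf{Step 2 (Decreasing the matrices):} Let $(\theta,A)\in\M$. Fix an index $p$, a unit vector $e$ and $\sigma>0$. Laminate $(\theta,A)$, with normal $e$, with the tuple of a cell of type (I), taken in the proportion $\tau=\sigma A(W_p(r_p))e\cdot e$. Let $r_p\to0$, keeping the other radii fixed.

By \eqref{eq:cells}, $\tau\to0$ and $A(W_p(r_p))\to0$. So the densities, and the matrices of index $i\ne p$, tend to $\theta_i$ and $A_i$. By \eqref{eq:lam}, the quadratic form of index $p$ tends to
\[
\min_{s\in\R}\big\{|\xi-se|^2_{A_p}+s^2/\sigma\big\}=(A_p^{-1}+\sigma\,e\otimes e)^{-1}\xi\cdot\xi .
\]
By Step 1 the limit is in $\M$. If $0<A_p'\le A_p$, then $(A_p')^{-1}-A_p^{-1}$ is a sum of at most $d$ matrices $\sigma\,e\otimes e$. Hence $\M$ is stable under decreasing the matrices, as long as they remain positive.

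\textbf{Step 3 (Conclusion):} Let $(\theta,A)\in\G_N$, with sets $P_i^n$ as in the definition. The homogenized tuples of their mixtures belong to $\M$. By \eqref{eq:mix} and the inequality $A^\kappa(P)\ge A(P)+\kappa I$, a subsequence converges to a tuple with densities $\tau_{r,i}(\theta_i)$ and with matrices at least $\gamma_r(A_i+4r^2I)$. Steps 1 and 2 give $\mathcal T_r(\G_N)\subset\M$.

Finally, a measurable field with values in the compact set $\mathcal T_r(\G_N)$ is a uniform limit of finitely valued ones, and Lemma \ref{lem:cont} applies.
\end{proof}

\subsection{The partition and the test functions}\label{ss:part}

Let $\X$ have a diffusion matrix $a$. Fix a cascade, with solution $u$, map $\Phi=(\pi,u)$, law $\mu$, and $g$ as in \eqref{eq:g}. Points of $\R^{d+k}$ are written $p=(x,z)$. The range of $\Phi$ lies in a compact convex set $\mathcal K=\overline D\times[-M,M]^k$. Define $\bar a$, with $0\le\bar a\le I$, by $\Phi_\#(am)=\bar a\mu$. In the rest of this section, $C$ depends only on $\X$ and the cascade.

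We first write the cascade as a balance law in $\R^{d+k}$. This law is local even if $\E$ has jumps.

\begin{lemma}\label{lem:balance}
There are a Borel field $B$ of $k\times d$ matrices with $B\bar a^{1/2}\in L^2(\mu)$, and a finite measure $\Gamma$ on $\mathcal K$ with values in the nonnegative symmetric $k\times k$ matrices, such that for all $\varphi\in C^\infty(\R^{d+k})$
\begin{equation}\label{eq:balance}
\int B\bar a\,(\nabla_x\varphi+B^T\nabla_z\varphi)\,d\mu+\int d\Gamma\,\nabla_z\varphi=\int g\,\varphi\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Since $R_\lambda$ preserves positivity, there is a symmetric measure $\sigma_\lambda\ge0$ on $\mathcal K\times\mathcal K$ with $\int\varphi(p)\psi(p')\,d\sigma_\lambda=\frac\lambda2\langle\varphi(\Phi),R_\lambda\psi(\Phi)\rangle$. For smooth $\varphi$ and $\psi$,
\begin{equation}\label{eq:jump}
\int(\varphi(p)-\varphi(p'))(\psi(p)-\psi(p'))\,d\sigma_\lambda\longrightarrow\E(\varphi(\Phi),\psi(\Phi))\qquad(\lambda\to\infty).
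\end{equation}
So the matrix measures $(p-p')\otimes(p-p')\,\sigma_\lambda$ are bounded. Let $\Sigma$ be a weak limit along a subsequence. Define a nonnegative matrix measure $S$ on $\mathcal K$ by
\[
\int\varphi\,dS=\int\Big(\int_0^1\varphi(p'+s(p-p'))\,ds\Big)d\Sigma(p,p').
\]
By \eqref{eq:jump} and \eqref{eq:g}, the blocks of $S$ satisfy
\begin{equation}\label{eq:S}
\int dS_{zx}\nabla_x\varphi+\int dS_{zz}\nabla_z\varphi=\E(u,\varphi(\Phi))=\int g\,\varphi\,d\mu .
\end{equation}

We claim that $S_{xx}=\bar a\mu$. Use the identity $(s-s')^4=4(s^3-s'^3)(s-s')-3(s^2-s'^2)^2$, and \eqref{eq:diff} with $v=1$, polarized. They give
\[
\int(x_l-x_l')^4\,d\sigma_\lambda\longrightarrow4\E(\pi_l^3,\pi_l)-3\E(\pi_l^2)=0 .
\]
By the Cauchy--Schwarz inequality, $\int|p-p'|^2|x-x'|^2d\sigma_\lambda\to0$. Hence $\Sigma_{xx}$ is concentrated on $\{p=p'\}$. For $f=\xi\cdot\pi$ and $v=\varphi(\Phi)$, \eqref{eq:jump} now gives
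\[
\E(f,vf)-\tfrac12\E(f^2,v)=\lim_\lambda\int\frac{\varphi(p)+\varphi(p')}2\,(\xi\cdot(x-x'))^2\,d\sigma_\lambda=\int\varphi\,d(S_{xx}\xi\cdot\xi),
\]
and the claim follows from \eqref{eq:diff}.

Let $\mathsf s$ be the density of $S$ with respect to $\mu+\tr S$, and let $B=\mathsf s_{zx}\mathsf s_{xx}^+$, where $^+$ denotes the pseudoinverse. Since $\mathsf s\ge0$, we have $S_{zx}=B\bar a\mu$, and the Schur complement $\Gamma=S_{zz}-B\bar aB^T\mu$ is nonnegative. Then \eqref{eq:S} becomes \eqref{eq:balance}.
\end{proof}

The next proposition is the central step. The exchange measures $c_{ij}$ that it provides are scalar and nonnegative, and they serve all $k$ components of the cascade at once.

\begin{prop}\label{prop:part}
For every $\delta\in(0,1)$ there are disjoint Borel sets $U_1,\dots,U_N$ covering $\mu$-almost all of $\mathcal K$, affine maps $\ell_i:\R^d\to\R^k$, and finite measures $c_{ij}\ge0$ and $E_{ij}$ on $\overline D$, the latter with values in $\R^k$, such that
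\begin{enumerate}
\item $|z-\ell_i(x)|\le C\delta$ for $(x,z)\in U_i$;
\item $\sum_i\int_{U_i}|(B-\nabla\ell_i)\bar a^{1/2}|^2\,d\mu\le\delta$;
\item $\sum_{i<j}\int|\ell_i-\ell_j|\,d|E_{ij}|\le C\delta$;
\item for all $v_1,\dots,v_N\in C^\infty(\R^d)$,
\[
\sum_i\int_{U_i}(B\bar a\nabla v_i-g\,v_i)\,d\mu+\sum_{i<j}\int(v_i-v_j)\big((\ell_i-\ell_j)\,dc_{ij}+dE_{ij}\big)=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Gamma=\hat\Gamma\nu$ with $\nu=\tr\Gamma$. Let $T=(B\bar a\mu,\ B\bar aB^T\mu+\Gamma)$, so that \eqref{eq:balance} reads $\int dT\,\nabla\varphi=\int g\varphi\,d\mu$.

\textbf{Step 1 (Freezing the coefficients):} Approximate $B$ and $\hat\Gamma$ by continuous fields, the second one nonnegative, and evaluate them at the points $h\alpha$, $\alpha\in\Z^{d+k}$. For small $h\in(0,1)$ we get matrices $B_\alpha$ and $\Gamma_\alpha\ge0$ such that
\begin{equation}\label{eq:freeze}
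\sum_\alpha\int\chi_\alpha|(B-B_\alpha)\bar a^{1/2}|^2d\mu\le\delta^2,\qquad\sum_\alpha\int\chi_\alpha|\hat\Gamma-\Gamma_\alpha|\,d\nu\le\delta
\end{equation}
for every partition of unity with $\chi_\alpha$ supported in $\{|p-h\alpha|_\infty\le3h\}$. Consequently
\begin{equation}\label{eq:Xi}
\sum_\alpha\int\chi_\alpha\,d|\Xi_\alpha|\le C\delta,\qquad\text{where }\ \Xi_\alpha=B\bar a(B-B_\alpha)^T\mu+(\hat\Gamma-\Gamma_\alpha)\nu .
\end{equation}
Let $O_\alpha$ be an orthogonal matrix whose columns $o_{\alpha,l}$ are eigenvectors of $\Gamma_\alpha$, with eigenvalues $\gamma_{\alpha,l}\ge0$.

\textbf{Step 2 (Two shifted grids):} Let $0<\sigma<1/2$, and let $\beta\in C_c^\infty(-\sigma,\sigma)$ be nonnegative with integral one. Put $\rho=\one_{[0,1]}*\beta$. For a vector $y$, set
\[
\rho(y)=\prod_l\rho(y_l),\qquad\beta_l(y)=\beta(y_l)\prod_{l'\ne l}\rho(y_{l'}).
\]
The integer translates of $\rho$ sum to one, and $\partial_l\rho(y)=\beta_l(y)-\beta_l(y-e_l)$.

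Let $\eta=\delta h$. For shifts $\omega\in[0,1]^{d+k}$, $\omega'\in[0,1]^k$ and an index $i=(\alpha,q)\in\Z^{d+k}\times\Z^k$, define
\begin{gather*}
\chi_\alpha(p)=\rho(p/h-\alpha-\omega),\qquad y_\alpha(p)=\eta^{-1}O_\alpha^T(z-B_\alpha x)-\omega',\\
\psi_i=\rho(y_\alpha-q),\qquad\varphi_i=\chi_\alpha\psi_i,\qquad\ell_i(x)=B_\alpha x+\eta\,O_\alpha q .
\end{gather*}
Then $\sum_i\varphi_i=1$, and $|z-\ell_i(x)|\le C\eta$ on the support of $\psi_i$. Only a finite set of indices, which can be chosen independently of $\sigma,\omega,\omega'$, is relevant on $\mathcal K$.

\textbf{Step 3 (Exchanges):} We use the test function $\varphi=\sum_i\varphi_i(p)v_i(x)$ in \eqref{eq:balance}. This gives
\begin{equation}\label{eq:tested}
\sum_i\int\varphi_i(B\bar a\nabla v_i-gv_i)\,d\mu+I_1+I_2=0,
\end{equation}
where, writing $i=(\alpha,q)$,
\[
I_1=\sum_i\int v_i\psi_i\,dT\,\nabla\chi_\alpha,\qquad I_2=\sum_i\int v_i\chi_\alpha\,dT\,\nabla\psi_i .
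\]
Since $\sum_i\psi_i\nabla\chi_\alpha=\sum_\alpha\nabla\chi_\alpha=0$,
\begin{equation}\label{eq:I1}
I_1=\sum_{i,j}\int(v_i-v_j)\,\varphi_j\psi_i\,dT\,\nabla\chi_\alpha .
\end{equation}
The gradient of the $l$-th component of $y_\alpha$ is $\eta^{-1}(-B_\alpha^To_{\alpha,l},\,o_{\alpha,l})$, and $T$ maps this vector to $\eta^{-1}(\gamma_{\alpha,l}\,o_{\alpha,l}\,\nu+\Xi_\alpha o_{\alpha,l})$. Also $\ell_{\alpha,q}-\ell_{\alpha,q-e_l}=\eta\,o_{\alpha,l}$. Summing by parts in $q$, we get
\begin{equation}\label{eq:I2}
I_2=\sum_{\alpha,q,l}\int(v_{\alpha,q}-v_{\alpha,q-e_l})\,\chi_\alpha\,\beta_l(y_\alpha-q)\Big[\frac{\gamma_{\alpha,l}}{\eta^2}(\ell_{\alpha,q}-\ell_{\alpha,q-e_l})\,d\nu+\frac1\eta\,d\Xi_\alpha\,o_{\alpha,l}\Big].
\end{equation}

Enumerate the indices and project all measures on the variable $x$. Then $I_1+I_2$ has the form of the last sum in (iv). The measures $c_{ij}\ge0$ come from the first term in the bracket of \eqref{eq:I2}. The measures $E_{ij}$ come from its second term and from \eqref{eq:I1}. Each $E_{ij}$ is supported in the closed set $\{|\ell_i-\ell_j|\le C\eta\}$.

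\textbf{Step 4 (Choice of the shifts):} Fix $p$. The mean of $\sum_q\beta_l(y_\alpha(p)-q)$ over $\omega'$ equals $1$. The mean of $\sum_\alpha|\nabla\chi_\alpha(p)|$ over $\omega$ is at most $2(d+k)/h$. By \eqref{eq:freeze}, \eqref{eq:Xi} and the choice $\eta=\delta h$, the quantity
\[
Q_\sigma(\omega,\omega')=\frac\eta\delta\sum_{i<j}|E_{ij}|(\overline D)+\eta^2\sum_{i<j}c_{ij}(\overline D)
\]
has mean at most $C$, uniformly in $\sigma$. Let $\sigma\to0$ along a sequence. By Fatou's lemma, $\liminf Q_\sigma\le C+1$ on a set of shifts of positive measure.

For almost every shift, $\mu$ does not charge the faces of the sets
\[
U_{\alpha,q}=\{p:\ p/h-\alpha-\omega\in(0,1)^{d+k},\ \ y_\alpha(p)-q\in(0,1)^k\},
\]
and then $\varphi_i\to\one_{U_i}$ $\mu$-a.e. Fix a shift with both properties. Along a subsequence realizing the lower limit, $c_{ij}$ and $E_{ij}$ converge weakly. In the limit, \eqref{eq:tested} gives (iv) and \eqref{eq:freeze} gives (ii). The bound on $Q_\sigma$ and the support of $E_{ij}$ give (iii). Finally, (i) holds because $\eta\le\delta$.
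\end{proof}

\subsection{Energy estimate and proof of the main theorem}

\begin{prop}\label{prop:suff}
Let $d\geq3$. Every admissible unfolded domain $\X$ is a limit of open subsets of $D$.
\end{prop}

\begin{proof}
Fix a cascade and $\delta\in(0,1)$, and apply Proposition \ref{prop:part}. We construct a system $\X'$, as in Proposition \ref{prop:real}, on which the law of the cascade is within $C\sqrt\delta$ of $\mu$ in the bounded Lipschitz distance. By Lemma \ref{lem:metric} this is enough. Recall that $C$ is independent of $\delta$ and $N$.

\textbf{Step 1 (Densities and conductivities):} Let $X_i=\Phi^{-1}(U_i)$ and
\[
\theta_i=\pi_*\one_{X_i},\quad A_i=\pi_*(\one_{X_i}a),\quad J_i=\pi_*\big(\one_{X_i}(B\bar a)(\Phi)\big),\quad G_i=\pi_*\big(\one_{X_i}g(\Phi)\big).
\]
All these functions are in $L^2(D)$. By (i), (ii) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bulk0}
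|\theta_ig(x,\ell_i)-G_i|\le C\delta\,\theta_i,\qquad|(\nabla\ell_iA_i-J_i)\xi|\le h_i\,|\xi|_{A_i},\qquad\sum_i\int_Dh_i^2\le\delta,
\end{equation}
where $h_i^2=\pi_*\big(\one_{X_i}|(B-\nabla\ell_i)\bar a^{1/2}|^2(\Phi)\big)$.

By admissibility, $(\theta,A)\in\G_N$ a.e. Put $(\theta',A')=\mathcal T_r(\theta,A)$. For small $r$ we have $\theta_i'\ge\theta_i/2$ and $A_i'\ge A_i/2$. Moreover, the formula for $\mathcal T_r$ shows that $(\theta_i'-\theta_i)(\theta_i')^{-1/2}$ and $(A_i'-A_i)(A_i')^{-1/2}$ tend to zero uniformly as $r\to0$. By \eqref{eq:bulk0}, we can therefore fix $r$ so that $\sum_i\int|\theta_i'-\theta_i|\le\delta$ and
\begin{equation}\label{eq:bulk}
\sum_i\int_D\Big(\big|(\nabla\ell_iA_i'-J_i)(A_i')^{-1/2}\big|^2+\frac{|\theta_i'g(x,\ell_i)-G_i|^2}{\theta_i'}\Big)\le C\delta .
\end{equation}

\textbf{Step 2 (Smoothing the fluxes):} Let $\zeta\in C_c^\infty(D)$ be a probability density, and put $M_sv(x)=\int v((1-s)x+sy)\zeta(y)\,dy$ for $0<s<1$. Since $D$ is convex, the adjoint $M_s^*$ maps measures on $\overline D$ into $C_c^\infty(D)$. It preserves positivity, it moves mass by at most $s\operatorname{diam}D$, and it tends strongly to the identity of $L^2(D)$ as $s\to0$.

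Applying (iv) to the functions $M_sv_i$, we obtain
\begin{equation}\label{eq:smooth}
\sum_i\int_D(\tilde J_i\nabla v_i-\tilde G_iv_i)+\sum_{i<j}\int_D(v_i-v_j)\big((\ell_i-\ell_j)\tilde c_{ij}+\tilde E_{ij}\big)=0 .
\end{equation}
Here $\tilde J_i=(1-s)M_s^*J_i$, $\tilde G_i=M_s^*G_i$, $\tilde c_{ij}=M_s^*c_{ij}\geq0$ and
\[
\tilde E_{ij}=M_s^*E_{ij}+M_s^*\big((\ell_i-\ell_j)c_{ij}\big)-(\ell_i-\ell_j)M_s^*c_{ij}.
\]
By density, \eqref{eq:smooth} holds for all $v\in H^1(D)^N$. The difference of the last two terms in $\tilde E_{ij}$ tends to zero in $L^1$ as $s\to0$. Using (iii), we fix $s$ so small that \eqref{eq:bulk} holds with $\tilde J_i,\tilde G_i$ in place of $J_i,G_i$, and $\sum_{i<j}\int|\ell_i-\ell_j||\tilde E_{ij}|\le C\delta$.

\textbf{Step 3 (Exchange coefficients):} Choose $\eps>0$ with $\eps\sum_{i<j}\int|\tilde E_{ij}|\le\delta$, and set
\[
c_{ij}'=\tilde c_{ij}+\frac{|\tilde E_{ij}|}{|\ell_i-\ell_j|+\eps}\in L^\infty(D).
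\]
Let $\X'$ be the system with coefficients $(\theta',A',c')$. The vectors $c'_{ij}(\ell_i-\ell_j)$ and $(\ell_i-\ell_j)\tilde c_{ij}+\tilde E_{ij}$ differ by at most $2|\tilde E_{ij}|$. Moreover,
\[
\sum_{i<j}\int_D|\tilde E_{ij}||v_i-v_j|\le\Big(\sum_{i<j}\int_D|\tilde E_{ij}|\big(|\ell_i-\ell_j|+\eps\big)\Big)^{1/2}\E'(v)^{1/2}\le C\sqrt\delta\,\|v\|_{H'} .
\]
Regard $\ell=(\ell_i)_i$ as an $\R^k$-valued function on $\X'$. Subtracting \eqref{eq:smooth} and using \eqref{eq:bulk}, we find
\[
\Big|\E'(\ell,v)-\int g(\pi',\ell)\,v\,dm'\Big|\le C\sqrt\delta\,\|v\|_{H'}\qquad\forall v\in H'.
\]

\textbf{Step 4 (Laws):} By Lemma \ref{lem:stab}, the solution $u'$ of the cascade on $\X'$ satisfies $\|u'-\ell\|_{L^2(m')}\le C\sqrt\delta$. Let $\varphi$ be $1$-Lipschitz with $|\varphi|\le1$, and consider the four numbers
\[
\int\varphi\,d\mu,\qquad\sum_i\int_D\theta_i\varphi(x,\ell_i),\qquad\sum_i\int_D\theta_i'\varphi(x,\ell_i),\qquad\sum_i\int_D\theta_i'\varphi(x,u_i').
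\]
Consecutive ones differ by at most $C\delta$, $\delta$ and $C\sqrt\delta$. The last one is the integral of $\varphi$ against the law on $\X'$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Part (i) follows from Propositions \ref{prop:comp} and \ref{prop:diff}. Part (ii) follows from Propositions \ref{prop:nec} and \ref{prop:suff}, together with Lemma \ref{lem:smooth} below.
\end{proof}

\section{The interpretation of admissibility}\label{sec:interp}

In this section $d\ge3$. We describe situations in which \eqref{eq:pack} can be decided by inspection.

\subsection*{Competition for space}

We have $\int_P|\xi+\nabla w|^2\le|P||\xi|^2+2\int_\T\one_P\,\xi\cdot\nabla w+\int_\T|\nabla w|^2$. Minimizing the right-hand side by Fourier series gives
\begin{equation}\label{eq:fourier}
A(P)\xi\cdot\xi\le|P||\xi|^2-\sum_{q\in\Z^d\setminus\{0\}}\frac{(q\cdot\xi)^2}{|q|^2}\,|\widehat{\one_P}(q)|^2 .
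\end{equation}
Taking the trace, we see that every tuple in $\G_N$ satisfies
\begin{equation}\label{eq:trace}
\tr A_i\le\theta_i(d-1+\theta_i).
\end{equation}

Parallel layers show that $(\theta_i,\theta_i(I-e_l\otimes e_l))_i\in\G_N$ whenever $\sum\theta_i\le1$. On the other hand, a tuple with $\theta_1,\theta_2>0$ and $A_i=\theta_i(I-e_i\otimes e_i)$, $i=1,2$, is not in $\G_2$. Indeed, by \eqref{eq:fourier}, the Fourier coefficients of $\one_{P_i^n}$ would tend to zero in $\ell^2$ on $\{q\neq0:q_i^2\le|q|^2/2\}$. These two sets cover $\Z^d\setminus\{0\}$, so we would get $|P_1^n\cap P_2^n|\to\theta_1\theta_2>0$. Thus \eqref{eq:pack} cannot be checked one continuum at a time.

\subsection*{Many continua}

When the continua share one diffusion matrix, we can use Schulgasser's construction for polycrystals \cite{Sc,ACLM}.

\begin{lemma}\label{lem:schul}
If $b$ is symmetric, $0\le b\le I$, $\tr b\le d-1$ and $\sum\theta_i\le1$, then $(\theta_i,\theta_ib)_i\in\G_N$.
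\end{lemma}

\begin{proof}
Fix $\kappa>0$. If $\kappa+\one_{P^n}$ $H$-converges in $\square$, then $A^\kappa(P^n)$ tends to the homogenized matrix of the limit. Apply this first to finely rescaled, rotated copies of a periodic structure. Apply it next to fine copies of two structures, placed in $\{y_l<\tau\}$ and $\{y_l>\tau\}$. Since \eqref{eq:lam} is monotone in the matrices, $\G_N^\kappa$ is stable under rotations and under lamination in coordinate directions. By Lemma \ref{lem:soft}, so is $\G_N$.

If $Ae=A'e$, formula \eqref{eq:lam} gives the arithmetic mean. Suppose that $(\theta_i,\theta_ib)_i\in\G_N$ with $b$ diagonal, and let $b'$ be obtained by exchanging two entries of $b$. Since $d\ge3$, we can laminate in a third direction. So every convex combination of $b$ and $b'$ has the same property.

Starting from $b=I-e_1\otimes e_1$, we reach in $d-1$ such steps every $I-\operatorname{diag}(p)$, with $p$ a probability vector. It remains to rotate and to decrease the matrices.
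\end{proof}

We say that $\X$ has \emph{diffuse fibres} if for every $\eps>0$ there is a finite partition of $X$ with $\pi_*\one_{X_i}\le\eps$ for all $i$.

\begin{prop}\label{prop:many}
Let $\X$ have diffusion matrix $a$.
\begin{enumerate}
\item If $a\le b(\pi)$, where $0\le b(x)\le I$ and $\tr b(x)\le d-1$, then $\X$ is admissible.
\item If $\X$ is admissible and has diffuse fibres, then $\tr a\le d-1$.
\end{enumerate}
So if the fibres are diffuse and $a$ depends only on $\pi$, admissibility is equivalent to $\tr a\le d-1$.
\end{prop}

\begin{proof}
In case (i), every partition has $A_i\le\theta_ib$, and Lemma \ref{lem:schul} applies. In case (ii), intersect a measurable set $X'$ with the parts of a fine partition and sum \eqref{eq:trace}. This gives $\int_{X'}\tr a\,dm\le(d-1+\eps)m(X')$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:univ}}]
The first statement follows from Proposition \ref{prop:many}(i) and Theorem \ref{thm:main}. Now let $1-1/d<c\le1$. For large $N$, choose distinct numbers $\alpha_1,\dots,\alpha_N$ with $d-1+1/N<d\alpha_i\le dc$. Consider the system with $\theta_i=1/N$, $A_i=\alpha_iI/N$ and no exchange. It has $a\le cI$ and it violates \eqref{eq:trace}.

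It remains to see that it is reduced. Let $f$ be a Neumann eigenfunction of $D$ with eigenvalue $\Lambda>0$. Then $f\ne0$ a.e., and $R_1f(\pi)/f(\pi)$ takes the distinct values $(1+\alpha_i\Lambda)^{-1}$ on the $N$ copies of $D$. So the observables generate all measurable sets. By Theorem \ref{thm:main}, the system is not a limit of open sets.
\end{proof}

\subsection*{One conducting continuum}

The next case covers models with memory, in which one continuum conducts and the rest of $X$ is an arbitrary family of traps.

\begin{prop}
Let $\X$ have a diffusion matrix which vanishes outside a set $X_1$. Suppose that, up to null sets, every measurable subset of $X_1$ has the form $X_1\cap\pi^{-1}(F)$ with $F$ Borel. Put $\theta_1=\pi_*\one_{X_1}$ and $A_1=\pi_*a$. Then $\X$ is admissible if and only if
\begin{equation}\label{eq:HS}
\tr(I-A_1)^{-1}\le\frac{d-\theta_1}{1-\theta_1}\qquad\text{a.e. in }\{\theta_1<1\}.
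\end{equation}
\end{prop}

\begin{proof}
We use the following part of the theorem of Murat--Tartar and Lurie--Cherkaev, see \cite[Section 2.2]{Al}. Let $0<\theta<1$, $\kappa>0$ and $\beta=1+\kappa$. If $|P|=\theta$, then $\tr(\beta I-A^\kappa(P))^{-1}\le(d-\theta/\beta)/(1-\theta)$. Moreover, for every symmetric $M\ge0$ with trace one, $\beta I-(1-\theta)(I-\theta M/\beta)^{-1}$ is a limit of such matrices $A^\kappa(P)$.

Letting $\kappa\to0$ shows that the elements of $\G_1$ satisfy \eqref{eq:HS}. Conversely, let $0\le A\le\theta I$ satisfy \eqref{eq:HS}, and write $(1-\theta)(I-A)^{-1}=I-\theta M_0$. Then $M_0\ge0$ and $\tr M_0\ge1$. With $M=M_0/\tr M_0$, the matrix above dominates $A$ for every $\kappa$. So $(\theta,A)\in\G_1$ by Lemma \ref{lem:soft}. The cases $\theta=0$ and $\theta=1$ are trivial. Thus \eqref{eq:HS} means that $(\theta_1,A_1)\in\G_1$ a.e., which is clearly necessary.

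For sufficiency, take any partition. At a.e.\ point of $D$, one part has matrix $A_1$ and density at least $\theta_1$, and the other parts have matrix zero. We enlarge the sets $P^n$ associated with $(\theta_1,A_1)$, which can only increase $A(P^n)$, and place the other parts in the complement.
\end{proof}

\subsection*{Brushes with arbitrary teeth}

Finally we return to the setting of \cite{AD,GGM}, now with no model tooth and no assumption on the base.

\begin{prop}
Suppose that every connected component of $\Omega_n\cap\{x_d>0\}$ has a projection on $\R^{d-1}$ of diameter at most $\eps_n\to0$. Then a subsequence converges to a reduced unfolded domain, and on $\{\pi_d>0\}$ its diffusion matrix is $\alpha\,e_d\otimes e_d$, with $0\le\alpha\le1$ measurable. For any matrix of this form, \eqref{eq:pack} holds automatically in $\{x_d>0\}$.
\end{prop}

\begin{proof}
We use the test function of \cite{BC,GGM,AD}. Let $l<d$. On each tooth let $q_n=x_l-\bar x_l$, where $\bar x$ is a point of that tooth. Let $w\in\mathcal D$, and let $t$ be the product of an observable and a smooth function of $x_d$ supported in $(0,\infty)$. Testing the equation of $w_n$ with $t_nq_n$ gives $\int t_n\partial_lw_n=O(\eps_n)$.

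So the $l$-th component of $\J w$ vanishes on $\{\pi_d>0\}$, and by density the same holds for all $w\in H$. Since $a$ is symmetric, it has the stated form. The last claim follows from Lemma \ref{lem:schul} with $b=e_d\otimes e_d$.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{Proof of Proposition \ref{prop:cells}}

Subdivide the grid into cubes of side $\eps$. In each of them place a rescaled copy of $(Y_i\cap\square)_i$, for the corresponding elementary cell. Let $\Omega_\eps^i$ be the interior of the union of the closures of the $i$-th pieces, intersected with $D$. These open sets are disjoint. Each $i$-th piece contains a copy of $W_i(r_0)\cap\square$, where $r_0$ is the smallest radius used.

In each $\eps$-cube contained in $D$, and for each $i<j$ with $c_{ij}>0$, we add a copy of the channel
\[
\{y\in\square:\ |y_1-s_j|<\varrho,\ |y_2-s_i|<\varrho,\ s_i+r_i\le y_3\le s_j-r_j\},\qquad4\varrho^2=\eps^2c_{ij}\,l_{ij},
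\]
where $l_{ij}=s_j-r_j-s_i-r_i$ is its length. For small $\eps$ the channels are disjoint. They touch the phases only at their ends, which lie on flat faces of $W_i(r_i)$ and $W_j(r_j)$. Their total volume is $O(\eps^2)$. Let $\Omega_\eps$ be the open set formed by the phases and the channels.

\medskip\noindent\textbf{Step 1 (Compactness):} Let $u_\eps$ be bounded in $H^1(\Omega_\eps)\cap L^\infty$. On each $\eps$-cube contained in $D$, let $\bar u_{\eps,i}$ be the mean of $u_\eps$ over the copy of $W_i(r_0)$, and put $\bar u_{\eps,i}=0$ elsewhere. We apply the Poincar\'e inequality in $Y_i\cap\square$ and in two adjacent copies of $W_i(r_0)\cap\square$. Summing over the cubes contained in $D$,
\begin{equation}\label{eq:poinc}
\sum_{i\text{-th pieces}}\int|u_\eps-\bar u_{\eps,i}|^2+\sum_{Q,Q'\text{ adjacent}}\eps^d\,|\bar u_{\eps,i}(Q)-\bar u_{\eps,i}(Q')|^2\le C\eps^2\int_{\Omega^i_\eps}|\nabla u_\eps|^2 .
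\end{equation}
So, along a subsequence, $\bar u_{\eps,i}\to u_i$ in $L^2(D)$ with $u_i\in H^1(D)$, and $\int_{\Omega_\eps^i}|u_\eps-u_i|^2\to0$. Near $\partial D$ we have used the $L^\infty$ bound.

\medskip\noindent\textbf{Step 2 (Lower bound):} On a cube of the original grid, define a matrix field by $\sigma(y)\xi=\one_{Y_i}(\xi+\nabla w_\xi)$, where $w_\xi\in H^1(Y_i)$ solves the cell problem. Let $\zeta$ be a smooth vector field with compact support in the intersection of this cube with $D$. The cell equation gives
\[
\int\sigma(x/\eps)\zeta\cdot\nabla u_\eps=-\sum_l\int u_\eps\,\sigma(x/\eps)e_l\cdot\nabla\zeta_l\longrightarrow\int A_i\zeta\cdot\nabla u_i,\qquad\int|\sigma(x/\eps)\zeta|^2\longrightarrow\int A_i\zeta\cdot\zeta .
\]
Optimizing over $\zeta$ and summing over the cubes,
\begin{equation}\label{eq:liminf}
\liminf_{\eps\to0}\int_{\Omega_\eps^i}|\nabla u_\eps|^2\ge\int_DA_i\nabla u_i\cdot\nabla u_i .
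\end{equation}

Let $m_i$ and $m_j$ be the means of $u_\eps$ over the two ends of a channel. By the Cauchy--Schwarz inequality, the energy in the channel is at least
\[
\eps^{d-2}\frac{4\varrho^2}{l_{ij}}(m_i-m_j)^2=\eps^dc_{ij}(m_i-m_j)^2 .
\]
The trace of an $H^1$ function on a box belongs to $L^p$ for some $p>2$. In the variable $y$, the ends have area of order $\eps^2$. H\"older's inequality therefore gives $\sum\eps^d|m_i-\bar u_{\eps,i}|^2\le C\eps^{2-4/p}\to0$, where the sum is over the channels, and likewise for $m_j$. Together with \eqref{eq:liminf}, this yields $\liminf\int_{\Omega_\eps}|\nabla u_\eps|^2\ge\E(u)$.

\medskip\noindent\textbf{Step 3 (Upper bound):} For $v_i\in C^\infty(\R^d)$, let
\[
v_{\eps,i}=v_i+\eps\,\chi(x)\sum_l\partial_lv_i\;w_{i,l}(x/\eps).
\]
Here $\chi$ is a cut-off vanishing near the faces of the original grid, and the $w_{i,l}$ are smooth approximations of the solutions of the cell problems. Use $v_{\eps,i}$ on $\Omega_\eps^i$. In a channel use $(1-\tau)v_{\eps,i}+\tau v_{\eps,j}$, where $\tau$ is affine in $y_3$ and runs from $0$ to $1$.

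The gradient in the channel is $(v_j-v_i)e_3/(\eps l_{ij})+O(1)$, so the energy of the channels tends to $\sum_{i<j}\int c_{ij}(v_i-v_j)^2$. The energy of the $i$-th phase tends to a limit which is as close as we wish to $\int A_i\nabla v_i\cdot\nabla v_i$.

\medskip\noindent\textbf{Step 4 (Conclusion):} Let $f_\eps$ be uniformly bounded, with $\int_{\Omega^i_\eps}|f_\eps-f_i|^2\to0$ for every $i$. The function $R_\lambda f_\eps$ is uniformly bounded and minimizes $\int|\nabla v|^2+\lambda\int|v-f_\eps|^2$ on $\Omega_\eps$. Also $\one_{\Omega^i_\eps}\to\theta_i$ weakly$^*$. By Steps 1--3, $R_\lambda f_\eps$ converges, in the same sense as $f_\eps$, to the minimizer for the system. Induction along a cascade proves (i).

For (ii), make the same construction on $\T$, without channels. It gives disjoint sets $P_i^\eps$ of measure $\int\vartheta_i$. Take almost minimizers $w_\eps$ for $A(P_i^\eps)\xi\cdot\xi$, normalized so that $\bar w_{\eps,i}$ has zero mean. By \eqref{eq:poinc} and the discrete Poincar\'e inequality on $\T$, a subsequence converges as in Step 1 to some $w\in H^1(\T)$. Then \eqref{eq:liminf}, applied to $\xi\cdot y+w_\eps$, gives
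\[
\liminf_{\eps\to0}A(P_i^\eps)\xi\cdot\xi\ge\int_\T|\xi+\nabla w|^2_{b_i}\ge b_i^{\rm hom}\xi\cdot\xi .
\]
This proves (ii). \qed

\subsection{Smooth connected sets}

\begin{lemma}\label{lem:smooth}
Let $d\ge2$. Every open set $\Omega\subset D$ is a limit of smooth connected open subsets of $D$.
\end{lemma}

\begin{proof}
If $\Omega_n$ increases to $\Omega$, the solutions of a cascade are bounded in $L^\infty$ and in $H^1$. So subsequences converge locally, weakly in $H^1$ and strongly in $L^2$. Testing with restrictions of functions in $H^1(\Omega)$ identifies the limit, and thus $\Omega_n\to\Omega$. Hence we may assume that $\Omega$ is smooth and $\overline\Omega\subset D$.

Add to $\Omega$ the $1/n$-neighbourhood of a polygonal line in $D$ which meets all its components. The added volume tends to zero, and $C^\infty(\R^d)$ is dense in $H^1(\Omega)$. Testing with smooth functions shows that these connected sets converge to $\Omega$. Each of them is an increasing union of smooth connected open sets.
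\end{proof}

\end{document}
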